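\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\bc}{{\mathbb C}}
\newcommand{\bp}{{\mathbb P}}
\newcommand{\bq}{{\mathbb Q}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\ex}{\operatorname{ex}}

\begin{document}

\title{The Alexander polynomial inequalities for rational cuspidal plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $C\subset\bp^2$ be a complex rational cuspidal curve of degree $d\geq3$, with cusps $p_1,\dots,p_\nu$. The degree places strong restrictions on the topological types of the cusps. Fern\'andez de Bobadilla, Luengo, Melle-Hern\'andez and N\'emethi \cite{FLMN} proposed one such restriction in terms of the product $\Delta(t)$ of the Alexander polynomials of the cusps. For $0\leq l\leq d-3$ let $c_l$ be the coefficient of $t^{ld}$ in $\Delta(t)/(1-t)^2$, and put
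$$N_l:=c_l-\binom{l+2}{2},\qquad N(t):=\sum_{l=0}^{d-3}N_lt^l .$$
One has $N_l=N_{d-3-l}$ and $N_0=0$.

\medskip\noindent{\bf Conjecture A} \cite{FLMN}. {\em For every rational cuspidal plane curve, $N_l\leq0$ for all $l$.}

\medskip
The main theorem of \cite{FLMN} says that $N\equiv0$ if the logarithmic Kodaira dimension $\bar\kappa$ of $\bp^2\setminus C$ is at most one. Such curves have $\nu\leq2$. Borodzik and Livingston \cite{BL} proved that $N\equiv0$ whenever $\nu=1$. From their work, Bodn\'ar and N\'emethi \cite{BN} and Nayar and Pilat \cite{NP} deduced Conjecture A for $\nu=2$. By Koras and Palka \cite{KP}, the only curve with $\nu\geq4$ is a quintic, for which the conjecture was checked in \cite{FLMN}.

For $\nu=3$, Bodn\'ar and N\'emethi found a counterexample of degree $8$. They proposed the following weaker statement, and verified it for the known curves.

\medskip\noindent{\bf Conjecture B} \cite{BN}. {\em For every rational cuspidal plane curve, $N(1)\leq0$.}

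\medskip
We determine the exact range of validity of Conjecture A, and we prove Conjecture B. For $a\geq b\geq1$, let $C_{a,b}$ be the curve of Flenner and Zaidenberg \cite{FZ1} of degree $d=a+b+2$ with multiplicity sequences $[d-2]$, $[2_a]$, $[2_b]$. (A subscript denotes repetition.)

\medskip\noindent{\bf Theorem 1.} {\em Let $C$ be any rational cuspidal plane curve.

(a) Conjecture A fails for $C$ if and only if $C=C_{a,b}$ with $d$ even, $d\geq8$ and $b\geq2$. For these curves and $l\leq(d-3)/2$, one has $N_l>0$ exactly when $l$ is odd and $l<\min\{b,\,d/3-1\}$.

(b) Conjecture B holds for $C$.

(c) Assume that $\nu\geq3$. Then $N(1)=0$ if and only if $C=C_{a,b}$ with $a-b\in\{0,2\}$, and $N\equiv0$ if and only if $C$ is $C_{1,1}$, $C_{2,2}$ or $C_{3,1}$.}

\medskip
Both conjectures come from the Seiberg--Witten invariant conjecture of N\'emethi and Nicolaescu \cite{NN}. For a superisolated singularity with tangent cone $C$, link $M$ and geometric genus $p_g$, one has $N(1)={\bf sw}(M)-(K^2+s)/8-p_g$ in the notation of \cite[2.4]{FLMN}. Hence Theorem 1 gives the following.

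\medskip\noindent{\bf Corollary.} {\em Every superisolated singularity with rational cuspidal tangent cone satisfies
$$p_g\geq{\bf sw}(M)-(K^2+s)/8 .$$
For $\nu\geq3$, equality holds exactly for the tangent cones $C_{b,b}$ and $C_{b+2,b}$.}

\medskip
By the results recalled above, only $\nu=3$ has to be treated. The proof has two parts.

(i) Let $(X,D)$ be the minimal log resolution of $(\bp^2,C)$. In sections 3 and 4 we show that $\kappa(2K_X+D)=-\infty$ if $\nu=3$. This is a case of Palka's Negativity Conjecture \cite{Pa}. By the work of Palka and Pe\l ka \cite{PP1,PP2}, it places $C$ in the list predicted by Piontkowski \cite{Pi}.

(ii) In sections 5 and 6 we determine or bound every coefficient $N_l$ for the curves of this list. The sums $N(1)$ for these curves were computed in \cite{BN}, and section 5 overlaps with that computation.

The framework of (i) is due to Palka and Koras \cite{Pa,KP0,KP}. It consists of running the minimal model program for $(X,\frac12D)$, adding the contracted curves to the boundary, and applying the logarithmic Bogomolov--Miyaoka--Yau inequality. We contract somewhat further than they do, which makes the Hodge index theorem effective. We also give the three branching $(-1)$-curves coefficient $\frac12$ in the inequality.

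\medskip
For $\nu=2$ we extend the vanishing statement of \cite{FLMN}, and give a partial converse.

\medskip\noindent{\bf Theorem 2.} {\em Assume that $\nu=2$.

(a) If $C\setminus\{p_1\}$ is isomorphic, as an abstract curve, to a curve $\{x^a=y^b\}$, then $N\equiv0$. This holds whenever $p_2$ is an ordinary cusp, with no assumption on $\bar\kappa$.

(b) If $\bar\kappa=2$ and $\kappa(2K_X+D)=-\infty$, then $N_1<0$.}

\medskip
Part (a) includes the bicuspidal curves with $\bar\kappa=1$, which are of Lin--Zaidenberg type (see \cite[\S8]{FLMN}). We do not prove (b) without its second hypothesis. Thus, for $\nu=2$, our description of the equality case is complete only for curves satisfying the Negativity Conjecture. Theorem 1 is unconditional.

\section{Notation and known results}

\subsection{The coefficients $c_l$.}
Let $\Gamma_j$ be the semigroup of $p_j$. Its Alexander polynomial is $\Delta_j(t)=(1-t)\sum_{\gamma\in\Gamma_j}t^\gamma$. In \cite{FLMN} one writes $\Delta=1+(t-1)\delta+(t-1)^2Q$, where $2\delta=(d-1)(d-2)$, and defines $c_l$ as the coefficient of $t^{(d-3-l)d}$ in $Q$. This agrees with our definition, because $t^{2\delta}\Delta(1/t)=\Delta(t)$.

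\subsection{Divisors.}
For a component $T$ of a reduced divisor $D$ on a smooth projective surface, put $\beta(T):=T\cdot(D-T)$. By adjunction,
\begin{equation}\label{adj}
(2K+D)\cdot T=4p_a(T)-4-T^2+\beta(T).
\end{equation}
A component of a normal crossing divisor is {\em branching} if it has valency at least three in the dual graph. A {\em twig} is a chain $T=T_1+\dots+T_r$ of smooth rational components with $\beta(T_1)=1$ and $\beta(T_i)=2$ for $i>1$. We call $T_1$ its {\em tip}, and write $T=[-T_1^2,\dots,-T_r^2]$.

Suppose that all $T_i^2\leq-2$. Let $\det T$ be the determinant of minus the intersection matrix, and put $\iota(T):=\det(T-T_1)/\det T\geq1/\det T$. Expanding the determinant gives
\begin{equation}\label{tip}
\iota(T)\geq\frac1a+\frac1{a\det T}\qquad\text{if $r\geq2$ and $T_1^2=-a$.}
\end{equation}
Recall that on a rational surface a nef divisor $M$ with $M^2=0$ and $K\cdot M<0$ is a multiple of the fibre of a ruling.

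\subsection{The classification results.}\label{known}
The surface $U:=\bp^2\setminus C$ is affine and $\bq$-acyclic, so $e(U)=1$. If $\nu\geq3$ then $\bar\kappa=2$ \cite{Wa}. If $\bar\kappa=2$ then $U$ contains no curve isomorphic to $\bc$ \cite{MT}.

If $\nu\geq4$, then $C$ is the quintic $[2_3],[2],[2],[2]$, by \cite[Theorem 1.1]{KP}. If $\nu=3$ and $\kappa(2K_X+D)=-\infty$, then by \cite[Theorem 1.3]{PP1} and \cite[Theorem 1.2]{PP2} the curve $C$ is one of the following:

(1) a curve $C_{a,b}$;

(2) the quintic $[2_2],[2_2],[2_2]$;

(3) the curve $[2k,2_k],[3_k],[2]$ of degree $2k+3$, $k\geq2$, from \cite{FZ2};

(4) the curve $[3k,3_k],[4_k,2_2],[2]$ of degree $3k+4$, $k\geq2$, from \cite{Fe}.

\subsection{Langer's inequality.}\label{langer}
Let $(S,B)$ be a projective log canonical surface pair such that a multiple of $K_S+B$ is effective. Then
$$(K_S+B)^2\leq3e_{\rm orb}(S,B)$$
by \cite[Theorem 0.1]{La}. Our pairs will locally be quotients of $(\bc^2,\alpha\{x=0\}+\alpha'\{y=0\})$, with $0\leq\alpha,\alpha'\leq1$, by a cyclic group of order $r\geq1$ acting diagonally and freely off the origin. For such pairs, $e_{\rm orb}$ is the Euler characteristic in which this point has weight $(1-\alpha)(1-\alpha')/r$.

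\section{The case $\nu=3$. Contractions and inequalities}

This section and the next one prove the following statement.

\subsection{Proposition.}\label{neg} {\em If $\nu=3$, then $\kappa(2K_X+D)=-\infty$.}

\medskip
Throughout both sections we assume, for a contradiction, that $2K_X+D$ is $\bq$-effective. Let $E$ be the strict transform of $C$, and $Z_j$ the reduced exceptional divisor over $p_j$. Let $B_j$ and $W_j$ be the last and the next to last exceptional curves over $p_j$. Then $B_j$ is a $(-1)$-curve of valency three, and $W_j$ is a non-branching $(-2)$-curve meeting it. Curves keep their names on other birational models.

\subsection{The contraction.}\label{contr}
Consider the successive centres blown up over a cusp. Let $m_i$ be the multiplicity of the curve at the $i$-th centre, and let $\pi_i\in\{0,1,2\}$ be the number of exceptional curves through that centre. Let $H$ be the class of a line and $\calE_i$ the total exceptional classes. Then
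\begin{equation}\label{gi}
2K_X+D=(d-6)H-\sum g_i\calE_i,\qquad g_i:=m_i+\pi_i-3\geq-1,
\end{equation}
where the sum runs over all three cusps.

Let $b_j$ be the last index over $p_j$ with $g_i>0$. If there is none, put $b_j=0$ and call $p_j$ {\em simple}. This happens exactly for the types $A_{2i}$, $E_6$, $E_8$. Undo all blow-ups over $p_j$ after the $b_j$-th, and call the resulting surface $X^\circ$. The curves $B_j$ and $W_j$ are contracted in this step. If $b_j>0$, let $L_j$ be the last remaining exceptional curve over $p_j$. It meets $E$ at one point, with multiplicity $m_{b_j}\geq2$.

Starting from $X^\circ$, contract $(-1)$-curves $\ell$ with $(2K+D)\cdot\ell\leq0$ as long as there are any, replacing $D$ by its image each time. We arrive at a smooth rational surface $Y$ with a reduced divisor $D_Y$. Write $K=K_Y$ and $G:=2K+D_Y$. Then $G$ is $\bq$-effective, and
\begin{equation}\label{min}
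G\cdot\ell\geq1\qquad\text{for every $(-1)$-curve $\ell\subset Y$.}
\end{equation}

\subsection{Lemma.}\label{struct}
{\em (a) Every contracted curve has $(2K+D)\cdot\ell\in\{0,-1\}$. Those outside the boundary come from disjoint $(-1)$-curves $A_1,\dots,A_n$ on $X$. Each $A_i$ meets $D$ transversally in two points, and misses the curves contracted by $X\to X^\circ$. Put $A:=\sum A_i$.

(b) $D_Y$ has only $ADE$ singularities. Let $(Y',D')$ be the minimal embedded resolution of those which are not nodes. Then $(X,D+A)\to(Y',D')$ contracts only non-branching curves lying on cycles of the dual graph. In particular, $D+A$ and $D'$ have the same twigs and the same branching components.}

\begin{proof}
We argue by induction along the process. Assume that (a) holds up to some stage, denoted for the moment by $(Y,D_Y)$. The divisor $2K_X+D$ is the pull-back of $G$ plus an effective exceptional divisor. So $(Y,\frac12D_Y)$ is klt, which means that $D_Y$ has $ADE$ singularities.

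The reduced preimage of $D_Y$ is $D+A$. Hence $X\to Y$ factors through $Y'$, and each step of $X\to Y'$ contracts a non-branching $(-1)$-curve. All $(-1)$-curves of $D$ are branching. So the curve contracted at such a step is an $A_i$, or it met a curve contracted earlier. Each $A_i$ lies on a cycle, and the neighbours of a non-branching curve on a cycle lie on that cycle. This proves (b) at this stage.

Let $\ell$ be the next curve to be contracted. If $\ell\not\subset D_Y$, then $\ell\cdot D_Y\leq2$. Since $U$ contains neither $\bp^1$ nor $\bc$, the curve $\ell$ meets $D_Y$ transversally at two smooth points. By (a), the curves contracted earlier map to singular points of $D_Y$, so $\ell$ avoids their images. If $\ell\subset D_Y$, then $G\cdot\ell=\beta(\ell)-3$. Here $\beta(\ell)\geq2$, since by (b) a tip of $D_Y$ is a tip of $D$ with the same self-intersection. So (a) persists.
\end{proof}

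\subsection{The invariants of $(Y,D_Y)$.}\label{inv}
The resolution of an $ADE$ curve singularity has at most one branching curve. So $B_1,B_2,B_3$ map to three distinct points of $Y$, again denoted by $p_1,p_2,p_3$, and $E$ is not contracted. A simple cusp is left unchanged by $X^\circ\to Y$. The curve $L_j$ is never contracted: on $X^\circ$ it has positive degree against $2K+D$, and once it meets a contracted curve its square is non-negative. Thus, on $Y$,
\begin{equation}\label{Lj}
G\cdot L_j>0\quad\text{or}\quad L_j^2\geq0 .
\end{equation}
In particular, $Y=X^\circ$ if $n=0$.

For a singular point $q$ of $D_Y$ with $r_q$ branches, put $\sigma_q:=\delta_q-r_q+1\geq0$, and let $\sigma:=\sum\sigma_q$. At $p_j$ a branch of $E$ is singular or tangent to $L_j$. Hence $\sigma_{p_j}\geq1$, with equality only for the types $A_2$ and $A_3$. In particular $\sigma\geq3$. Put
$$x:=-G\cdot K,\qquad\chi:=\chi(\calO_Y(G))=1+(G^2+x)/2 .$$
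The curve $D_Y$ has $\rho(Y)+n=10-K^2+n$ components, all rational, and its first Betti number is $n$. So $p_a(D_Y)=n+\sigma$. Adjunction for $D_Y=G-2K$ gives $p_a(D_Y)=\chi+x+K^2$. Therefore
\begin{equation}\label{K2}
K^2=\sigma+n-\chi-x,\qquad\#D_Y=10+\chi+x-\sigma .
\end{equation}

Let $\Theta$ be the sum of the maximal twigs of $D_Y$ made of $(-2)$-curves. Each of these twigs meets one further component, its {\em carrier}. By \ref{struct}(b), $X\to Y$ is an isomorphism near $\Theta$. So $E$ is not a carrier. Moreover, different twigs have different carriers: two twigs of $D$ with a common carrier are the first two twigs of some $Z_j$, and these cannot both consist of $(-2)$-curves.

Summing over the twigs $T_1+\dots+T_r$ of $\Theta$, put
$$\theta:=\sum\frac r{r+1},\qquad P:=G-\sum\ \sum_{i=1}^r\frac{r+1-i}{r+1}\,T_i .$$
Let $\theta_j$ be the part of $\theta$ coming from $Z_j$. By \eqref{adj}, $G\cdot T_1=-1$ and $G\cdot T_i=0$ for $i>1$. Hence $P$ is orthogonal to all $T_i$, and $P^2=G^2+\theta$, $P\cdot K=-x$. In other words,
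\begin{equation}\label{x}
x=2\chi-2+\theta-P^2 .
\end{equation}

\subsection{Lemma.}\label{nef}
{\em (a) $P$ is nef. If $K^2>0$, then $x\geq0$ and $K^2P^2\leq x^2$.

(b) $4\theta\leq\sum(r+1)\leq\#D_Y-1$, and $3\theta\leq7+3\chi-\sigma$.}

\begin{proof}
(a) The divisor $P$ is the pull-back of the image of $G$ under the contraction of $\Theta$. So if a curve $T$ has $P\cdot T<0$, then $T\not\subset\Theta$ and $T+\Theta$ is negative definite.

If $T$ is a $(-1)$-curve, this forces $T\cdot\Theta\leq1$. Then $P\cdot T>G\cdot T-1\geq0$ by \eqref{min}, a contradiction. Hence $K\cdot T\geq0$. Since $P-2K$ is effective and supported on $D_Y$, we get $T\subset D_Y$. Then $T\cdot\Theta\leq1$ again, so $G\cdot T\leq0$. By \eqref{adj}, $T$ is smooth and rational, with $T^2\leq-2$ and $\beta(T)\leq4+T^2$. If $T$ is a carrier, it is a $(-2)$-curve which prolongs its twig. Otherwise $G\cdot T<0$, and $T$ is a $(-2)$-tip. Both contradict the definition of $\Theta$.

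If $K^2>0$, then $-K$ is effective by Riemann--Roch, so $x\geq0$. The last inequality is the Hodge index theorem.

(b) We have $4r/(r+1)\leq r+1$. The twigs, their carriers and $E$ have no components in common. This gives the first chain of inequalities. The second inequality follows from it, \eqref{K2} and \eqref{x}.
\end{proof}

\subsection{The orbifold inequality.}\label{orb}
By \ref{struct}(a), $\chi$ is also the Euler characteristic of $2K_X+D$. Since $D$ is a rational tree, Riemann--Roch gives $(K_X+D)^2=\chi-2$. Hence $(K_X+D+A)^2=\chi-2+n$. Also $e(X\setminus(D+A))=1$.

Consider the boundary $D+A-\sum\epsilon_jB_j$. If all $\epsilon_j=\frac12$, it is at least $\frac12D$, so its log canonical divisor is $\bq$-effective. If $\chi\geq2$, we may take $\epsilon_j=1$ for any one index $j$. Indeed, $h^0(2K_X+D)\geq\chi\geq2$ and $(2K_X+D)\cdot B_j=0$, so $2K_X+D-B_j$ is effective.

In each $Z_j$ choose a set $S_j\ni W_j$ of non-branching components of $D+A$, and contract it. The resulting pair is of the kind described in \ref{langer}. Some of the connected components of $S_j$ are twigs. Let $\iota_j$ be the sum of their numbers $\iota(T)$. Put $\eta_j:=1-\sum1/\det T$, summing over those of them which meet $B_j$. Let $-s_j$ be the square of the image of $B_j$; then $s_j\leq\frac12$.

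The orbifold Euler number of the pair is $1-\sum\epsilon_j\eta_j$. The square of its log canonical divisor is $\chi-2+n+\sum(\iota_j-2\epsilon_j\eta_j-\epsilon_j^2s_j)$. So Langer's inequality reads
$$\chi+n+\sum_j\big(\iota_j+\epsilon_j\eta_j-\epsilon_j^2s_j\big)\leq5 .$$
Let $w_j$ be the maximum of the $j$-th summand over all $S_j$, for $\epsilon_j=\frac12$. Let $w_j^*$ be its maximum when $\epsilon_j=1$ is allowed too. Then, for any numbering of the cusps,
\begin{equation}\label{bmy}
w_1+w_2+w_3\leq5-\chi-n;\qquad w_1^*+w_2+w_3\leq5-\chi-n\quad\text{if }\chi\geq2 .
\end{equation}

\subsection{Lemma.}\label{cost}
{\em (a) $w_j\geq\theta_j+\frac38$ and $w_j^*\geq\theta_j+\frac12$.

(b) Suppose that $D_Y$ has at most two branches at $p_j$, or three branches of which one is a $(-2)$-curve with $\beta=2$. Then $w_j\geq\theta_j+\frac58$. This applies in particular if $\sigma_{p_j}=1$.

(c) Suppose that $A$ does not meet $Z_j$, as is the case for a simple cusp. Then $w_j\geq\frac78$, and $w_j>1$ for the type $A_4$. If moreover $\theta_j>0$, then $w_j^*>\frac54$.}

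\begin{proof}
(a) Let $S_j$ consist of $W_j$ and the part of $\Theta$ in $Z_j$. If $W_j$ is not a tip, the summand is $\theta_j+\epsilon_j-\epsilon_j^2/2$. If $W_j$ is a tip, the summand is $\theta_j+\frac58$ for $\epsilon_j=\frac12$.

(b) We may assume that $W_j$ is not a tip. In $D'$, hence in $D+A$, the curve $B_j$ meets a twig $T$ which is disjoint from $\Theta$ and whose tip has square $-2$ or $-3$. For the types $A_i$, $D_{2i+1}$, $E_6$, $E_7$, $E_8$, such a twig occurs in the resolution graph. In the case of three branches, the given $(-2)$-curve becomes a $(-3)$-tip.

Add $T$ to the set used in (a). If $T=[3]$, the summand is $\theta_j+\frac13+\frac13-\frac1{24}=\theta_j+\frac58$. If $T$ has length at least two, then $\iota(T)-1/(2\det T)>\frac14$ by \eqref{tip}. This quantity is gained over the bound $\theta_j+\frac38$.

(c) Let $S_j$ consist of all non-branching components of $Z_j$. Let $(a,b)$, with $a<b$, be the first Newton pair, and let $0<\bar b<a$ be the residue of $-b$ modulo $a$. The first two twigs have determinants $b$ and $a$, and their numbers $\iota$ are $\iota'=1-a/b$ and $\iota''=\bar b/a$.

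{\em One Newton pair.} Here $s_j=1/(ab)$, and the summand is
$$\epsilon_j+\Big(\iota'-\frac{\epsilon_j}b\Big)+\Big(\iota''-\frac{\epsilon_j}a\Big)-\frac{\epsilon_j^2}{ab}.$$
Take $\epsilon_j=\frac12$. If $b>2a$, the first bracket is at least $\frac12$, and the summand exceeds $1$. If $b<2a$, then $b=2a-\bar b$, and the summand is
$$1+\frac{2\bar b-1}{2a}-\frac{\bar b+1}{2b}-\frac1{4ab}\ \geq\ 1-\frac3{4ab}\ \geq\ \frac78 .$$
If $\theta_j>0$, take $\epsilon_j=1$. One of the two twigs has a $(-2)$-tip and length at least two, so its bracket is at least $\frac13$ by \eqref{tip}. The other bracket is non-negative. Also $ab>12$, since the cusp is not simple. Hence $w_j^*>\frac54$.

{\em Several Newton pairs.} With $z=b/a$ we have $\iota'+\iota''=1-1/z+\lceil z\rceil-z>\frac12$. This sum exceeds $\frac23$ if $z>2$ or $z\leq\frac32$, and so whenever one of the first two tips is a $(-2)$-curve.

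Let $h\geq2$ be the determinant of the last twig. The exceptional curves of the last Newton pair form a chain of determinant $1$, so $s_j\leq1/h$. Hence the last twig and $B_j$ together contribute at least
$$1/h+\epsilon_j(1-1/h)-\epsilon_j^2/h .$$
For $\epsilon_j=\frac12$ this exceeds $\frac12$, so $w_j>1$. It is at least $\frac58$ if we take $\epsilon_j=\frac12$ for $h=2$, and $\epsilon_j=1$ for $h\geq3$. So if a tip of $\Theta$ lies on one of the first two twigs, then $w_j^*>\frac23+\frac58>\frac54$. If $\theta_j>0$ and no tip of $\Theta$ lies there, add the first two twigs to the set used in (a). This gives $w_j>\frac12+\frac12+\frac38>\frac54$.
\end{proof}

\section{The case $\nu=3$. Proof of Proposition \ref{neg}}

\subsection{Lemma.}\label{cover}
{\em $G$ is neither trivial nor the class of a fibre of a ruling.}

\medskip
For plane sextics, the following argument is the classical one with $K3$ surfaces (cf. \cite{Yo}).

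\begin{proof}
In the two cases $\chi=1$ and $\chi=2$ respectively, and $x=2\chi-2$. Let $M\in|G|$ be general. Then $D_Y+M\sim2(G-K)$ has $ADE$ singularities. Since $e(D_Y)=e(Y)-1=11-K^2$, the total Milnor number of $D_Y$ is
$$e(D_Y)-2+2p_a(D_Y)=5+K^2+6\chi .$$
The curve $M$ adds $4(\chi-1)$ nodes.

Let $\tilde Y$ be the minimal resolution of the double cover of $Y$ branched along $D_Y+M$. Counting the classes from $Y$ and the exceptional curves, we get
$$\rho(\tilde Y)\geq(10-K^2)+(1+K^2+10\chi)=11+10\chi .$$
On the other hand, $K_{\tilde Y}^2=2G^2=0$, $\chi(\calO_{\tilde Y})=1+\chi$ and $p_g(\tilde Y)=h^0(G)=\chi$. So $\tilde Y$ is regular, and Noether's formula gives $h^{1,1}(\tilde Y)=10+10\chi$. This is a contradiction.
\end{proof}

\subsection{Reduction to $\chi\in\{1,2\}$ and $x\geq1$.}
If $\chi\leq0$, then $\theta\leq\frac43$ by \ref{nef}(b). So $x<0$ by \eqref{x}, and $K^2>0$ by \eqref{K2}. This contradicts \ref{nef}(a).

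By \eqref{bmy} and \ref{cost}(a), we have $\chi+n\leq3$. If $\chi=3$, then $n=0$, and \ref{cost}(c) gives $\sum w_j\geq\frac{21}8>2$, against \eqref{bmy}. So $\chi\in\{1,2\}$.

Suppose that $x\leq0$. Then $K^2>0$, so $x=0$, and $P\equiv0$ by the Hodge index theorem. Now \eqref{x} gives $\chi=1$ and $\theta=0$. Thus $G$ is trivial, against \ref{cover}. So $x\geq1$.

\subsection{The case $\chi=2$.}
Here $n\leq1$, so $A$ misses at least one $Z_j$. Suppose that $\theta_1>0$. If $n=0$, then \ref{cost} gives $w_1^*+w_2+w_3>\frac54+\frac78+\frac78=3$. If $n=1$ and $A$ misses $Z_1$, this sum exceeds $\frac54+\frac38+\frac38=2$. If $n=1$ and $A$ meets $Z_1$, it is at least $1+\frac78+\frac38>2$. All three contradict \eqref{bmy}.

Hence $\theta=0$, and $G$ is nef with $G^2=2-x$. If $x=2$, then $G$ is the class of a fibre, against \ref{cover}. So $x=G^2=1$.

By Riemann--Roch, $G+K$ is effective, and $G\cdot(G+K)=0$. Its components have negative square by the Hodge index theorem, and none is a $(-1)$-curve by \eqref{min}. Hence $(G+K)^2=K\cdot(G+K)\geq0$, and so $G=-K$. Now \eqref{K2} gives $\sigma+n=4$.

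If $n=1$, then $\sigma=3$, and \ref{cost} gives $\sum w_j\geq\frac78+\frac58+\frac58>2$, against \eqref{bmy}. If $n=0$, then $Y=X^\circ$ is obtained by eight blow-ups, all with $g_i=1$. But $g_1=g_2=1$ means $(m_1,m_2)=(4,3)$, and then $m_3=1$. So every $b_j\leq2$, a contradiction.

\subsection{The case $\chi=1$, $x\geq2$.}
For $\chi=1$ we have $\theta=x+P^2\geq1$, and \eqref{bmy} with \ref{cost}(a) gives
\begin{equation}\label{one}
\theta+\tfrac98\leq w_1+w_2+w_3\leq4-n .
\end{equation}
So $n\leq1$. Suppose that $x\geq2$. Then $n=0$, and \ref{nef}(b) gives $x=2$ and $\sigma\leq4$.

If $\sigma=4$, all inequalities in \ref{nef}(b) are equalities. So $\Theta$ consists of four disjoint curves, and $P^2=0$. The nef divisor $2P=2G-\Theta$ has $K\cdot2P=-4$, so it is twice a fibre. Then $\Theta$ is divisible by $2$ in $\operatorname{Pic}Y$. This is impossible, since $H$ and the exceptional curves of $Y\to\bp^2$ form a basis of $\operatorname{Pic}Y$.

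If $\sigma=3$, each $p_j$ is of type $A_2$ or $A_3$ on $D_Y$. A point of type $A_2$ would give $\sum w_j\geq2+\frac78+\frac58+\frac58>4$. So all three are of type $A_3$. Then $m_{b_j}=2$, hence $\pi_{b_j}=2$ and $b_j\geq3$. By \eqref{K2}, $\sum b_j=9$. So the image of each $Z_j$ in $Y$ is the chain $[3,1,2]$, and $\theta=\frac32<x$. This is a contradiction.

\subsection{The case $\chi=x=\theta=1$.}
Now $\Theta=T+T'$ consists of two disjoint curves, with carriers $V$ and $V'$. The divisor $F:=2P=2G-T-T'$ is nef, with $F^2=0$ and $K\cdot F=-2$. So it is the class of a fibre of a ruling, and $T,T'$ are vertical.

A $(-1)$-curve $\ell$ in a fibre has $(T+T')\cdot\ell=2G\cdot\ell\geq2$. Hence the only singular fibre is $T+2\ell+T'$, and $\#D_Y=\rho(Y)+n=4+n$. It follows that $n=1$ and
$$D_Y=E+V+V'+T+T'.$$
By \eqref{Lj}, each $L_j$ is $V$ or $V'$, so some cusp is simple. Two simple cusps would give $\sum w_j\geq1+\frac78+\frac78+\frac38>3$, against \eqref{one}. So we may assume that $p_3$ is simple, $L_1=V$ and $L_2=V'$.

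We have $D_Y\cdot F=4$. The curves $V,V'$ are horizontal, and $E\cdot F\geq2$ because $E$ is singular at $p_3$. So $V,V'$ are sections, $E\cdot F=2$ and $E\cdot\ell=1$. The normalization of $E$ is a rational double cover of $\bp^1$, ramified at $p_3$ and at the smooth point $E\cap\ell$. Hence $p_3$ is a double point, and all other branches of $E$ are smooth.

If $D_Y$ had two branches at both $p_1$ and $p_2$, then $\sum w_j\geq1+\frac58+\frac58+\frac78>3$. So there is a third branch, say at $p_1$. It lies on $E$ or on $V'$. It is transversal to the two tangent branches, since the singularity is $ADE$. As the first Betti number of $D_Y$ is $1$, there are just two branches at $p_2$, and $E+V+V'$ has no other point with several branches. Therefore
$$p_a(E)+V\cdot V'=\delta_{p_3}+1 .$$

The class $K+E$ is orthogonal to $T,T',\ell$, so it is a multiple of $F$. Intersecting with $E$ gives $K+E\equiv(p_a(E)-1)F$. Since $F\cdot V=1$, we have $G\cdot V=1$. Thus
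$$1=(K+E)\cdot V+(K+V)\cdot V+V'\cdot V+T\cdot V=p_a(E)+V\cdot V'-2 .$$
So $\delta_{p_3}=2$, and $p_3$ is of type $A_4$. By \ref{cost}, $w_3>1$ and $w_1+w_2\geq1+\frac38+\frac58$. This contradicts \eqref{one}.

\subsection{The case $\chi=x=1$, $\theta>1$.}
Here $P^2=\theta-1>0$, so every curve orthogonal to $P$ has negative square. Each $p_j$ contributes at least $2$ to $4p_a(E)+\beta(E)$. So $G\cdot E=0$ would give $E^2\geq2$ by \eqref{adj}. Since $G\cdot E=P\cdot E$, we conclude that $G\cdot E\geq1$.

Each twig of $\Theta$ has $G$-degree $-1$, its carrier has $G$-degree at least $1$, and the other components have non-negative $G$-degree. But $G\cdot D_Y=G^2+2x=1$. Therefore $E$ and the carriers have $G$-degree exactly $1$, and
\begin{equation}\label{light}
G\cdot T=0,\quad T^2<0\qquad\text{for every other component $T$ of $D_Y-\Theta$.}
\end{equation}
By \eqref{Lj}, every $L_j$ is a carrier.

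\medskip\noindent{\bf Case 1: $n=1$.}
Then $K^2=\sigma-1$, so $(\sigma-1)(\theta-1)\leq1$ by \ref{nef}(a). If $\Theta$ had three or more twigs, we would get $\sigma=3$ and $\sum w_j\geq\frac32+\frac{15}8>3$. So there are exactly two carriers, and $\theta\geq\frac12+\frac23$. As in the previous subsection, we may assume that $p_3$ is simple and that the carriers are $L_1$ and $L_2$.

The curve $E+L_1+L_2$ has first Betti number at most $1$. So it has only two branches at one of $p_1,p_2$, say at $p_2$. If $D_Y$ has a third branch at $p_2$, this branch is a $(-2)$-curve with $\beta=2$, by \eqref{light}, \eqref{adj} and \eqref{min}. So \ref{cost}(b) applies to $p_2$, and
$$w_1+w_2+w_3\geq\tfrac76+\tfrac38+\tfrac58+\tfrac78>3 .$$
This contradicts \eqref{one}.

\medskip\noindent{\bf Case 2: $n=0$.}
Then $Y=X^\circ$, and the image of each $Z_j$ has $G$-degree $0$. For a non-simple cusp, \eqref{gi} turns this into
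$$0=\sum_{i\leq b_j}g_i(1-\pi_i)=m_1-3-\sum_{\pi_i=2}(m_i-1).$$
On $X$ we have $1=E\cdot Z_j=m_1-\sum_{\pi_i=2}m_i$. So exactly two centres over the cusp have $\pi_i=2$. Such a cusp has multiplicity $3$, or it has multiplicity $4$ and two Newton pairs. Its sequence $(g_1,\dots,g_{b_j})$ is respectively
$$(0,1,\dots,1)\qquad\text{or}\qquad(1,2,\dots,2,0,1),$$
where the block of twos may be empty. In the first case $\sigma_{p_j}\geq2$.

Let $n_0,n_1,n_2$ be the total numbers of entries $0,1,2$. So $n_0\geq1$ is the number of non-simple cusps. From $x=1$, $G^2=-1$ and \eqref{K2} we get
$$n_1+2n_2=3(d-6)-1,\qquad n_1+4n_2=(d-6)^2+1,\qquad n_0+n_1+n_2=11-\sigma\leq8 .$$
Hence $(d,n_1,n_2)$ is $(7,2,0)$, $(8,5,0)$ or $(9,6,1)$. The last triple forces $n_0=1$, but neither sequence has six ones and a two. So $n_2=0$. Then each non-simple cusp contains exactly one twig of $\Theta$, and $n_0\geq2$. For $d=7$ there would be two sequences $(0,1)$, giving $\theta=1$. Thus $d=8$.

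Since $n_1$ is odd, some non-simple cusp has multiplicity $3$, so $\sigma\geq4$. As $n_0=6-\sigma$, we get $\sigma=4$ and $n_0=2$. The two sequences are then $(0,1,1,1)$ and $(1,0,1)$. So $C$ has four consecutive triple points at one cusp, and a quadruple point at another.

By B\'ezout's theorem, no line passes through three of these five points. So the conic through them is smooth. Since $4\cdot3+4=2d$, it passes through no other centre. On $Y$ it is a $(-1)$-curve of $G$-degree $4-(0+1+1+1)-1=0$. This contradicts \eqref{min}, and completes the proof of Proposition \ref{neg}. \qed

\section{$N(t)$ for the curves $C_{a,b}$}

By symmetry it is enough, here and in the next section, to consider $1\leq l\leq(d-3)/2$. We write $z_+:=\max\{z,0\}$.

\subsection{Theorem.}\label{fz}
{\em Let $C=C_{a,b}$ and $1\leq l\leq(d-3)/2$.

(a) If $d$ is odd, then $N_l\leq0$, and $N_l<0$ for odd $l$.

(b) If $d$ is even, then
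$$N_l=\min\{b-l,\ (d-3l-3)/2\}\ \text{ for odd $l$},\qquad N_l=-l/2-(l/2-b)_+\ \text{ for even $l$}.$$
Moreover $N(1)=-m(m-1)$, where $m=(a-b)/2$.}

\begin{proof}
Define $f(n)$ by
$$\sum_nf(n)t^n=\frac{(1+t^{2a+1})(1+t^{2b+1})}{(1-t^2)^2},$$
and put $\varphi(s):=(s-a)_++(s-b)_+$. Then
$$f(2s-1)=\varphi(s),\qquad f(2s)=s+1\ \ (0\leq s\leq d-2),\qquad f(n)=n-d+3\ \ (n\geq2d-4).$$
The elements of $\Gamma_1=\langle d-2,d-1\rangle$ up to $ld$ are uniquely of the form $j(d-2)+i$ with $0\leq i\leq j$. Also $\Delta_2\Delta_3/(1-t)=(1-t)\sum f(n)t^n$. So the sum over $i$ telescopes, and
$$c_l=\sum_{j=0}^l\Big(f\big(ld-j(d-2)\big)-f\big(ld-j(d-1)-1\big)\Big).$$
For $j\leq l-2$ both arguments are at least $2d-4$, and the term equals $j+1$. Since $f(2l)=l+1$, we obtain
\begin{equation}\label{Nl}
N_l=f(2l+d-2)-f(l+d-2)-f(l-1)-l .
\end{equation}

(a) Let $d=2q+1$. For $l=2u$, \eqref{Nl} gives $N_l=\varphi(q+2u)-\varphi(q+u)-2u-\varphi(u)$. This is non-positive, because $\varphi$ has slope at most $2$. For odd $l$ it gives
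$$N_l=\varphi(l+q)-2l-1-q=-\min\{l+1+b,\ q\}.$$

(b) Let $d=2q$, so that $a=q-1+m$ and $b=q-1-m$. Then \eqref{Nl} gives
$$N_{2u-1}=q-3u-(m-u)_+,\qquad N_{2u}=-u-\big(m-(q-1-u)\big)_+ .$$
These are the stated formulas. Sum them over $1\leq l\leq q-2$. The terms $q-3u$ and $-u$ add up to zero, for either parity of $q$. The other terms give $-\sum_{v=1}^{q-2}(m-v)_+=-m(m-1)/2$. By symmetry, $N(1)$ is twice this.
\end{proof}

\section{Conjecture A for the second Flenner--Zaidenberg series and for Fenske's series}

\subsection{Theorem.}\label{fe}
{\em For the curves (3) and (4) of \ref{known}, one has $N_l\leq0$ for all $l$, and $N_1<0$.}

\subsection{Notation.}
Put $e=2$ for the series (3), and $e=3$ for the series (4). Then $d=e(k+1)+1$. With $\Gamma':=\langle k,k+1\rangle$ and $\lambda:=ek(k+1)+1$, the semigroup $\Gamma_1$ is the disjoint union of the sets $i\lambda+e\Gamma'$, $0\leq i<e$. The semigroup $\Gamma_2$ is $\langle3,3k+1\rangle$ for $e=2$, and $\langle4,4k+2,8k+5\rangle$ for $e=3$. Define $\phi$ by
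$$\sum_n\phi(n)t^n=(1-t+t^2)\sum_{\gamma\in\Gamma_2}t^\gamma,\qquad\text{so that}\qquad c_l=\sum_{\gamma\in\Gamma_1}\phi(ld-\gamma).$$
The table gives $\phi(n)$ for $n\equiv0,1,\dots,e\pmod{e+1}$. Beyond the listed ranges, $\phi(n)=1$.
$$\begin{array}{c|c|c}
e&\text{range}&\phi\\ \hline
2&0\leq n\leq3k&1,-1,1\\
2&3k+1\leq n\leq6k+1&2,0,0\\ \hline
3&0\leq n\leq4k+1&1,-1,1,0\\
3&4k+2\leq n\leq8k+4&2,-1,2,-1\\
3&8k+5\leq n\leq12k+5&2,0,1,0
\end{array}$$

For a finite progression $S$ of non-negative integers with difference $e$, put $\ex(S):=\sum_{n\in S}(\phi(n)-1)$. By the table, $\phi(n)=2$ implies $\phi(n-e)\leq0$. Hence
\begin{equation}\label{exc}
\ex(S)\leq1,\qquad\text{and}\qquad\ex(S)\leq0\ \text{ unless }\phi(\min S)=2 .
\end{equation}

\subsection{The range $1\leq l<k$.}\label{small}
The elements of $\Gamma_1$ up to $ld$ are uniquely of the form $\gamma=e(jk+i)$ with $0\leq i\leq j$. For $j=l-r$, the numbers $ld-\gamma$ form a progression $S_r$ with $l-r+1$ terms, running from $l+er(k+1)$ to $(e+1)l+erk$. Together, $S_0,\dots,S_l$ have $\binom{l+2}2$ terms. The only other progression which can contain non-negative terms is $S_{-1}$. Its largest term is $v:=(e+1)l-ek\leq l-e$. So
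$$N_l=\sum_{r=0}^l\ex(S_r)+\psi(v),\qquad\text{where }\ \psi(n):=\phi(n)+\phi(n-e)+\phi(n-2e)+\cdots .$$
We have $\psi(n)=0$ for $n<0$. In the first range of the table, $\psi(n+e(e+1))=\psi(n)+1$, and the initial values are
$$1,-1,2,0,1,1\quad(e=2),\qquad\qquad1,-1,1,1,0,0,2,0,1,1,1,1\quad(e=3).$$
The progression $S_0$ lies in the first range, and its terms are congruent to $0,1,\dots,l$ modulo $e+1$.

Let $e=2$. By \eqref{exc}, only $S_2$ can have positive excess. Hence $N_1\leq-2$, and in general
$$N_l\leq-2\lceil l/3\rceil+1+\psi(v).$$
For $l=2,3$ we have $\psi(v)\leq1$. For $l\geq4$ we have $\psi(v)\leq2+\lfloor(l-2)/6\rfloor$. In both cases $N_l\leq0$.

Let $e=3$. Only $S_1,S_2,S_3$ can have positive excess, so
$$N_l\leq-2\lceil l/4\rceil-\lfloor(l+1)/4\rfloor+\min\{l,3\}+\psi(v).$$
For $l\geq5$ this is non-positive, since $\psi(v)\leq2+\lfloor(l-3)/12\rfloor$. For $l=1,2,3,4$ the bound is $\psi(v)-1$, $\psi(v)$, $\psi(v)$, $\psi(v)$ respectively. In these cases $\psi(v)\leq0$ unless $v=0$, that is, unless $(l,k)=(3,4)$. For that pair $\min S_2=33$ and $\phi(33)=-1$, so the bound improves by $1$, to $N_3\leq0$. Thus $N_l\leq0$ and $N_1<0$.

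\subsection{The range $l\geq k$.}
Write $l=k+h$. Then $h=0$ if $e=2$, and $0\leq h\leq(k+1)/2$ if $e=3$. Since $ld<2\lambda-2$, we have
\begin{equation}\label{two}
c_l=\sum_{\gamma\in\Gamma'}\phi(ld-e\gamma)+\sum_{\gamma\in\Gamma'}\phi(hd+k-1-e\gamma).
\end{equation}

The arguments in the second sum form the progressions of \ref{small}, with $h$ in place of $l$, shifted by $k-1$. The one with $r=-1$ has no non-negative term, except possibly $1$, where $\phi=-1$. By \eqref{exc}, only those with $r=1,2,3$ can have positive excess. So the second sum is at most $\binom{h+2}2+\min\{h,3\}$.

The first sum has $\lfloor ld/e\rfloor+1-\binom k2$ terms with non-negative argument. The integers outside $\Gamma'$ are the numbers $k^2-k-1-\gamma$ with $\gamma\in\Gamma'$. So the first sum equals this number of terms plus $\Sigma+\Sigma'$, where
$$\Sigma:=\sum_{n\geq0,\ n\equiv ld\ ({\rm mod}\ e)}\big(\phi(n)-1\big),\qquad
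\Sigma':=\sum_{\gamma\in\Gamma'}\Big(1-\phi\big(hd+(2e+1)k+e+e\gamma\big)\Big).$$
Substituting in \eqref{two} gives
\begin{equation}\label{big}
N_l\leq h+\lfloor l/e\rfloor+1+\min\{h,3\}+\Sigma+\Sigma' .
\end{equation}
We evaluate $\Sigma$ by averaging over the $e$-th roots of unity in the polynomial
$$\Phi(t):=\sum_{n\geq0}(\phi(n)-1)t^n=\frac{\Delta_2(t)\Delta_3(t)-1}{1-t}.$$

Let $e=2$. Then $\Phi(1)=-3k-1$, while $\Phi(-1)$ is $1$ for even $k$ and $4$ for odd $k$. So $\Sigma=\frac12(\Phi(1)+(-1)^k\Phi(-1))\leq-3k/2$. Only the argument $5k+2$ can contribute to $\Sigma'$, so $\Sigma'\leq1$. By \eqref{big}, $N_k\leq2-k\leq0$.

Let $e=3$ and $k\geq3$. Then $\Phi(1)=-6k-3$. For a primitive cube root of unity $\omega$, we have
$$|\Delta_2(\omega)|=|1+\omega^{4k+2}|\,|1+\omega^{8k+5}|\leq2,\qquad|\Delta_3(\omega)|=2 .$$
Hence $|\Phi(\omega)|\leq5/\sqrt3<3$, and the integer $\Sigma$ is at most $-2k$. There are three subcases.

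If $h=0$, only the arguments $7k+3$, $10k+3$, $10k+6$ can contribute to $\Sigma'$, and $\Sigma'\leq2+1+1$. So $N_l\leq\lfloor k/3\rfloor+5-2k\leq0$.

If $h=1$, only $10k+7$ can contribute, and $\Sigma'\leq1$. So $N_l\leq\lfloor(k+1)/3\rfloor+4-2k\leq0$.

If $h\geq2$, then $\Sigma'=0$. Since $h+\lfloor l/3\rfloor\leq k$, we get $N_l\leq h+1-k\leq0$.

Finally let $e=3$ and $k=2$. Then $d=10$ and $\Gamma_1=\langle6,9,19\rangle$. The table gives $(c_1,c_2,c_3)=(2,3,6)$, so $(N_1,N_2,N_3)=(-1,-3,-4)$. This proves Theorem \ref{fe}. \qed

\subsection{Proof of Theorem 1.}
For $\nu\leq2$, Conjecture A holds by \cite{BL,BN,NP}, and it implies Conjecture B. For $\nu\geq3$, Proposition \ref{neg} shows that $C$ is one of the curves listed in \ref{known}. The quintics $[2_2],[2_2],[2_2]$ and $[2_3],[2],[2],[2]$ have $N(t)=-6t$ and $N(t)=-8t$ respectively \cite[2.7]{FLMN}. By Theorem \ref{fe}, the curves (3) and (4) satisfy Conjecture A and have $N(1)<0$. By Theorem \ref{fz}(a), so do the curves $C_{a,b}$ of odd degree.

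For $C_{a,b}$ of even degree, Theorem \ref{fz}(b) gives the stated set of positive coefficients. This set is non-empty exactly when $b\geq2$ and $d\geq8$. Also $N(1)=-m(m-1)\leq0$, with equality exactly when $a-b\in\{0,2\}$. Finally, $N\equiv0$ for $d=4,6$, while $N_2<0$ for $d\geq8$. \qed

\section{The case $\nu=2$. Proof of Theorem 2}

For two cusps, $\Delta(t)/(1-t)^2$ is the product of the Poincar\'e series of the two semigroups. Hence
\begin{equation}\label{pairs}
c_l=\#\{(\gamma_1,\gamma_2)\in\Gamma_1\times\Gamma_2:\ \gamma_1+\gamma_2=ld\}.
\end{equation}

\subsection{Proof of (a).}
By hypothesis, $C^\circ:=C\setminus\{p_1\}$ has coordinate ring $\bc[s^a,s^b]$, and $\Gamma_2=\langle a,b\rangle$. If $p_2$ is an ordinary cusp, this is automatic, since the coordinate ring is then $\bc+s^2\bc[s]$.

The dualizing sheaf of $C^\circ$ is trivial, because $C^\circ$ is isomorphic to an affine plane curve. It is also the restriction of $\calO(d-3)$, and $d\geq4$. The group $\operatorname{Pic}C^\circ$ is unipotent, hence torsion free. So $\calO(1)$ has a nowhere vanishing section $\zeta$ on $C^\circ$. On the normalization, $\zeta$ has order $d$ at $p_1$.

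Let $F\neq0$ be a form of degree $l\leq d-3$, and let $\gamma_1\in\Gamma_1$ be its intersection multiplicity with $C$ at $p_1$. Then $F/\zeta^l\in\bc[s^a,s^b]$ has degree $ld-\gamma_1$, so $ld-\gamma_1\in\Gamma_2$. Forms of degree $l$ restrict injectively to $C$. So $\gamma_1$ takes $\binom{l+2}2$ distinct values as $F$ varies. By \eqref{pairs}, $N_l\geq0$. The opposite inequality is Conjecture A for $\nu=2$. \qed

\subsection{Proof of (b).}
By \cite[Theorem 1.3]{PP1} and \cite[Theorem 1.2]{PP2}, the curve belongs to one of the families $\mathcal A,\dots,\mathcal J$ listed there. Let $\mu_1$ and $\mu_2$ be the multiplicities of its cusps. We show that $c_1\leq2$.

In the families $\mathcal G$ and $\mathcal J$, one has $d=2\mu_1+1$ and $\Gamma_1\cap[0,d]=\{0,\mu_1,2\mu_1\}$. Since $1\notin\Gamma_2$, \eqref{pairs} gives $c_1\leq2$.

In all the other families, $\mu_1+\mu_2=d$ and $\mu_1\neq\mu_2$; say $\mu_1>\mu_2$. The only candidates in \eqref{pairs} are $(0,d)$, $(\mu_1,\mu_2)$ and $(d,0)$. Suppose that $d\in\Gamma_1$. Since $\mu_1<d<2\mu_1$, the number $d$ is then the intersection multiplicity of $C$ with its tangent line at $p_1$. This line gives a copy of $\bc$ in $U$, against \ref{known}. So $c_1\leq2$ in this case too. \qed

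\end{document}
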